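# Invariant Measures for Typical Unimodal Maps with a Large Real Critical Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large real $\alpha$, almost every unimodal map $|x|^\alpha+c$ has an attracting cycle or an absolutely continuous invariant probability measure, and the maps with an attracting cycle are dense. This proves the conjecture of Martens and Nowicki for these exponents and shows in addition that the infinitely renormalizable parameters have measure zero.

## 1. Introduction

One expects a Lebesgue typical member of a family of interval maps to have an SBR-measure, that is, a measure describing the statistics of almost every orbit. We study this question for
$$q_t(x)=-2t|x|^\alpha+2t-1,\qquad x\in[-1,1],\quad t\in[0,1],$$
where the critical exponent $\alpha>1$ is real. Let $\mathcal P$ be the set of parameters with an attracting cycle and $\mathcal R$ the set of infinitely renormalizable parameters. Let $\mathcal M$ be the set of parameters with an absolutely continuous invariant probability measure.

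Martens and Nowicki [MN], together with Lyubich [L2], proved that $\mathcal P\cup\mathcal R\cup\mathcal M$ has full measure when $\alpha=2$. They conjectured the same for every $\alpha>1$.

Much more is now known for even integers $\alpha$.

- The set $\mathcal P$ is dense [GS], [L1], [KSS].
- A typical map has a unique SBR-measure [BSS2].
- A typical map outside $\mathcal P\cup\mathcal R$ is Collet–Eckmann [AM], [ALS].
- The set $\mathcal R$ has measure zero [L3], [AL], [C].

These proofs use that $q_t$ is a polynomial. For other exponents, the closest results are the following. Levin, Shen and van Strien [LSS] proved transversality for large $\alpha$ under a restriction on the combinatorics. Gorbovickis and Yampolsky [GY] proved hyperbolicity of renormalization of bounded type for $\alpha$ near an even integer. The preprint [BR], which we do not use, asserts monotonicity of the kneading sequence for all $\alpha>1$. To our knowledge, neither the conjecture nor the density of $\mathcal P$ was known for any exponent other than an even integer.

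**Theorem A.** *There is $\alpha_0$ such that for every real $\alpha\ge\alpha_0$:*

1. *$\mathcal P\cup\mathcal M$ has full Lebesgue measure in $[0,1]$;*
2. *$\mathcal P$ is dense in $[0,1]$.*

**Corollary.** *For $\alpha\ge\alpha_0$ a typical $q_t$ has a unique SBR-measure. The set $\mathcal R$ has measure zero, and so does the set of parameters with a wild attractor* [BKNS].

For $t<1/2$ the map $q_t$ has an attracting fixed point. For $t\ge 1/2$ it is affinely conjugate to
$$f_c(x)=|x|^\alpha+c,\qquad c=-(2t-1)(2t)^{1/(\alpha-1)}\in[-2^{1/(\alpha-1)},0],$$
and $t\mapsto c$ is a diffeomorphism. We use the parameter $c$ from now on. Theorem A comes from a statement about individual maps.

**Theorem B.** *Let $\alpha\ge\alpha_0$ and suppose that all cycles of $f_c$ are repelling. Then $c\in\overline{\mathcal P}$. Moreover, either $|Df_c^n(c)|\to\infty$, or there are intervals $I_n\subset\mathcal P$ and a constant $C$ with*
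$$|I_n|\to0,\qquad \operatorname{dist}(c,I_n)\le C|I_n|.$$

The main step, in Section 3, is a norm on vector fields which is not increased by lifting through $z\mapsto \pm(z-c)^{1/\alpha}$. It replaces the Teichmüller norm. Section 4 uses it to turn a small local perturbation with a periodic critical point into an interval of $\mathcal P$ of definite relative size. Sections 5 and 6 produce such perturbations. No complex a priori bounds are needed.

Several ideas are borrowed.

- Contraction of quadratic differentials goes back to Thurston [DH]; see also [T].
- Iterated lifts of holomorphic motions are the method of [LSS].
- The passage from a small to a definite scaling factor is exploited in [ALS].
- Lemma 2.1 is close to estimates in [NS], and Lemma 2.2 is a version of the essentially bounded geometry of [Sh], [BSS2].
- Section 5 follows Sullivan's use of bounded geometry [Su].
- Almost holomorphic extensions are used in interval dynamics in [GSS].

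We do not prove the conjecture for $1<\alpha<\alpha_0$, because the errors in Proposition 3.2 are absorbed only for large $\alpha$. The constant $\alpha_0$ is not computed. The standard facts (A1)–(A6) are listed in the appendix.

## 2. Nice Intervals and Levels

Assume $\alpha\ge10$ and fix $f=f_c$ with all cycles repelling. Let $P$ be the closure of the orbit of $0$.

A point $r>0$ and the interval $T=(-r,r)$ are *nice* if the orbit of $r$ avoids $T$. An *entry domain* of $T$ is a component $J$ of the set of points outside $T$ whose orbit enters $T$. Its first entry map $F:J\to T$ is a diffeomorphism, called an *entry branch*. The first return map to $T$ is $R_T$.

When $0$ is recurrent, $T'$ denotes the return domain containing $0$, and $\sigma(T)=|T'|/|T|$ is the *scaling factor*. The return is *non-central* if $R_T(0)\notin T'$.

**Lemma 2.1.**

1. *For $0<s\le1/5$ there is $z\in[s,5s]$ whose orbit reaches $0$ and avoids $(-s,s)$ until then.*
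2. *Every entry domain $J$ of a nice interval $T$ satisfies $|J|\le|T|$.*

*Proof.* Let $(a,b)$ be a component of the set of positive points which are not nice. Let $k$ be minimal such that $|f^k(x)|<x$ for some $x\in(a,b)$. Then $f^k$ is monotone on $[a,b]$. A point of $(a,b)$ with $|f^k(x)|=x$ would be nice, so the strict inequality holds on all of $(a,b)$.

Since $0$ is not periodic, $a>0$. The points $a,b$ are periodic up to sign, and $|Df^k|>1$ at both. By the minimum principle, $|Df^k|\ge1$ on $[a,b]$. Up to its first entry into $T$, an orbit splits into steps of this kind. This proves 2.

The inequality in (A1), applied to $f^{k-1}$ on $f[a,b]$, gives
$$1\le\alpha^2(ab)^{\alpha-1}\Big(\frac{a+b}{b^\alpha-a^\alpha}\Big)^2 .$$
For $\alpha\ge10$ this forces $b<2a$. Hence $[s,5s]$ contains two nice points. Iterate the interval between them until it first covers $0$, and let $z$ be the preimage of $0$. ∎ (Lemma 2.1)

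We say that $f$ has *bounded scaling* if $0$ is recurrent and $\sigma(T)$ is bounded away from zero for all small nice $T$. For such maps we define *levels* $T_n$ as follows.

- If $f$ is infinitely renormalizable, the levels are the interiors of the successive restrictive intervals.
- Otherwise, start with a small nice $T_0$. Put $T_{n+1}=U''$, where $U$ is the first of $T_n,T_n',T_n'',\dots$ with a non-central return.

**Lemma 2.2.** *If $f$ has bounded scaling, there is $\delta>0$ such that for all large $n$, with $T=T_n=(-r,r)$:*

1. *all entry branches extend to diffeomorphisms onto $(1+\delta)T$;*
2. *$f(P\cap T)$ is covered by the entry domains $J_1\ni c,J_2,\dots,J_p$ which it meets, with $p\le1/\delta$ and $|J_i|\asymp r^\alpha$;*
3. *$P\cap T\subset(1-3\delta)T$. If $f$ is not infinitely renormalizable, then $f^{-1}(J_i)\subset(1-3\delta)T$ for all $i$.*

*Proof.* Part 1 follows from (A2) and (A3).

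Suppose first that $f$ is infinitely renormalizable. Then $p=1$, and $|J_1|\asymp r^\alpha$ because $R_T(T)\ni0$. Rescale $R_T$ to a map $R$ of $[-1,1]$ with $R(\pm1)=1$, and let $-a$ be its negative fixed point. These maps form a precompact family. Every limit has negative Schwarzian derivative and satisfies $DR\ge1$ on $[a,1]$. Hence
$$R(x)<x\quad\text{for }a\le x<1,\text{ also for the limit maps.}\tag{2.1}$$
If a limit had $R(0)=-1$, every neighbourhood of $0$ would have an iterate covering $0$. The return times of $0$ to the nice intervals $(-a,a)$ would tend to infinity, so their scaling factors would tend to zero. This proves 3.

Now suppose that $f$ is not infinitely renormalizable. By (A2) and (A3), the return domains have bounded hyperbolic length in $T$.

Let $I$ be a non-central return domain first visited by $0$ at time $k$, and let $C_I\ni0$ be the corresponding component of $f^{-k}(I)$. It is nice. On it, $\phi=R_T\circ f^k$ is $f$ followed by a diffeomorphism onto $T$. So for symmetric $V\subset C_I$,
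$$(|V|/|C_I|)^\alpha\le1-e^{-\operatorname{hyp}(\phi V,T)}.\tag{2.2}$$

Take $V=C_I'$. Then $\phi V$ lies in $C_I$ or in an entry domain of $C_I$. Iterate that interval by non-central branches until it lies in $T'$. Its hyperbolic length does not decrease, and its final length is at most $|C_I|$ by Lemma 2.1. Thus $\sigma(C_I)^\alpha\lesssim|C_I|/r$, and bounded scaling gives
$$|C_I|\gtrsim r.\tag{2.3}$$
If $I_2$ is first visited later than $I$, then $C_{I_2}\subset C_I$ and $\phi(C_{I_2})$ lies in a return domain. By (2.2), $|C_{I_2}|/|C_I|$ is bounded away from $1$. So only boundedly many return domains are visited.

Suppose that their relative lengths are not bounded below. Along a subsequence of levels, each visited domain is either *large*, of length $\asymp r$, or *small*, of length $o(r)$. The central domain is large, and large domains are at distance $\gtrsim r$ from $\partial T$.

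Put $x_j=R_T^j(0)$ and let $x_k$ be the first point in a small domain $I$. The derivative of $R_T$ is bounded on large domains. Hence $x_0,\dots,x_{k-2}$ are at distance $\gtrsim r$ from the ends of their domains. The same holds for $x_{k-1}$ unless $x_k$ is close to $\partial T$. In both cases, $x_k$ is at distance $\gtrsim r$ from $x_1,\dots,x_{k-1}$.

Let $H$ be the interval centred at $x_k$ whose length is a small fixed multiple of $r$. Its preimage at $x_{k-1}$ under the extended branch lies in $T$ and contains none of $x_0,\dots,x_{k-2}$. So $H$ pulls back diffeomorphically to a neighbourhood of $c$, which omits $f(r)$ by (A2). Therefore
$$|f(C_I)|\le r^\alpha\operatorname{hyp}(I,H)=o(r^\alpha),$$
contradicting (2.3). Thus all visited domains are large, which gives 2 and 3. ∎ (Lemma 2.2)

## 3. Lifting Vector Fields

In this section constants are independent of $\alpha$ unless they carry the subscript $\alpha$.

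A *curve* is the image $\Gamma$ of a proper embedding $h:\mathbb R\to\mathbb C$. Let $L(x,y)$ be a continuous logarithm of $\frac{h(x)-h(y)}{x-y}$, symmetric in $x,y$. We call $h$ and $\Gamma$ *$\epsilon$-flat* if
$$|L(x,y)-L(x,z)|\le\epsilon\Big(1+\Big|\log\Big|\frac{x-y}{x-z}\Big|\Big|\Big)\qquad(y,z\ne x).$$
On each component of $\mathbb C\setminus\Gamma$, let $\rho$ be the hyperbolic density and $D$ the hyperbolic distance, with curvature $-1$. Let $d$ be the Euclidean distance to $\Gamma$.

A positive, integrable, locally Lipschitz function $W$ on $\mathbb C\setminus\Gamma$ is *tame* if
$$|\nabla\log(W/\rho^2)|\le10\rho .$$
Sums of tame functions are tame. A *pair* $(Q,W)$ on $\Gamma$ consists of a tame $W$ and a rational function $Q=O(z^{-3})$ with $|Q|\le W$, whose poles are simple and lie on $\Gamma$. Its *mass* is $\int W$. We transform $Q$ as a quadratic differential and $W$ as an area form.

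For a vector field $v:\Gamma\to\mathbb C$ put
$$\langle Q,v\rangle=\sum_z v(z)\operatorname{Res}_zQ,\qquad \|v\|=\sup_{(Q,W)}\frac{|\langle Q,v\rangle|}{\int W}.$$
This seminorm is affinely invariant and vanishes on affine fields. By (A5), $|Q|$ is tame for every *three-point differential* $Q=1/((z-a_1)(z-a_2)(z-a_3))$ with distinct $a_i\in\Gamma$.

**Lemma 3.1.** *Let $h^t$, $0\le t\le1$, be proper embeddings with $h^0=\mathrm{id}$ whose velocity fields have norm at most $\ell$. Then they are quasisymmetric, with bounds depending only on $\ell$. If $\ell\le1$, they are $C\ell$-flat.*

*Proof.* Put $u=\log\frac{h^t(x)-h^t(y)}{h^t(x)-h^t(z)}$. Testing against the three-point differential with poles $h^t(x),h^t(y),h^t(z)$ gives $|\dot u|\le C\ell(1+|\operatorname{Re}u|)$. Now integrate. ∎ (Lemma 3.1)

Let $\Gamma$ be $\epsilon_0$-flat, where $\epsilon_0$ is a small absolute constant, and let $b\in\Gamma$. Use the coordinates
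$$z=b+e^{\alpha\zeta},\qquad x=\pm e^\zeta,\qquad\zeta=s+iy,$$
and put $\tau=2\pi/\alpha$. Let $\mathcal L$ be a lift to the $\zeta$-plane of the half of $\Gamma$ following $b$. It has a parametrization $H$ with
$$|H(s)-H(s')-(s-s')|\le\epsilon_0(1+|s-s'|).$$
So there is a smooth function $\gamma$, with its first five derivatives bounded by $1$, such that $\theta=y-\gamma(s)$ satisfies $|\theta|<1/100$ on $\mathcal L$. The *lifts* of $\Gamma$ and $v$ are
$$\tilde\Gamma=\{0\}\cup\pm e^{\mathcal L},\qquad\tilde v(x)=\frac x\alpha\,\frac{v(z)-v(b)}{z-b},\qquad \tilde v(0)=0 .$$

A pair $(Q,W)$ on $\tilde\Gamma$ gives two $i\pi$-periodic functions,
$$q(\zeta)=x^2\big(Q(x)+Q(-x)\big),\qquad\omega(\zeta)=|x|^2\big(W(x)+W(-x)\big).$$
The function $\omega$ is tame on the strip $S$ between $\mathcal L$ and $\mathcal L+i\pi$, and $\int_S\omega=\int W$. Let $\omega_s$ be its value at abscissa $s$ and $\theta=\pi/2$. By tameness,
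$$\omega\asymp\omega_s\quad\text{for }\tfrac18\le\theta\le\pi-\tfrac18,\qquad\omega_{s'}\le e^{C|s-s'|}\omega_s.\tag{3.1}$$

Fix a $\pi$-periodic $C^3$ function $0\le\chi(\theta)\le1$ which vanishes on $[-\frac12,\frac12]$, equals $1$ on $[\frac34,\pi-\frac34]$, and is comparable to the fourth power of the distance to $[-\frac12,\frac12]+\pi\mathbb Z$. The *defect* of the pair is
$$\Delta=\int\Big(\int\chi\omega\,dy-\Big|\int\chi q\,dy\Big|\Big)ds,$$
where the inner integrals are over one period.

A *part* of $(Q,W)$ consists of measurable functions $(Q',W')$ with $|Q'|\le W'$ and $|Q-Q'|\le W-W'$. Parts of $(q,\omega)$ are defined in the same way. Restrictions to subsets are parts, and so are sums of parts with disjoint supports.

**Proposition 3.2.** *Let $\alpha$ be large. For every pair $(Q,W)$ on $\tilde\Gamma$ there is a pair $(\hat Q,\hat W)$ on $\Gamma$ with the following properties.*

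1. *$\langle\hat Q,v\rangle=\langle Q,\tilde v\rangle$ for all $v$.*
2. *$\int\hat W\le\int W-\Delta/2$.*
3. *Let $z_*\notin\Gamma$ satisfy $d(z_*)\ge|z_*-b|/2$. Put $\Phi=(1+\cosh D(\cdot,z_*))^{-2}$ and $s=\alpha^{-1}\log|z_*-b|$. Then $|z_*-b|^2\hat W(z_*)\le C_\alpha\omega_s$, and on the component containing $z_*$,*
$$|\nabla\log(\hat W/\rho^2)|\le(10-\kappa_\alpha\Phi)\rho,\qquad\kappa_\alpha>0.$$
4. *Every part of $(q,\omega)$ supported in $|\theta|<1/2$ is pushed forward by $\zeta\mapsto z$ to a part of $(\hat Q,\hat W)$.*

*In particular, $\|\tilde v\|\le\|v\|$.*

*Proof.* **Step 1: construction.** The function $q$ tends to zero as $s\to\pm\infty$, so its residues on $\mathcal L$ sum to zero. Let $p$ be the $i\tau$-periodic meromorphic function with the same poles and residues on $\mathcal L$ which tends to zero at both ends. Define $\hat Q\,dz^2=p\,d\zeta^2$. This gives 1.

Choose a smooth $0\le\chi_0(\theta)\le1$, equal to $1$ for $|\theta|\le1.4$ and to $0$ for $|\theta|\ge\pi-1.4$, with $\sum_n\chi_0(\theta+n\pi)=1$. For $i\pi$-periodic $u$ put
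$$\Pi u(\zeta)=\sum_j(\chi_0u)(\zeta+ij\tau).$$
The operator $\Pi$ preserves integrals over a vertical period.

Write $p=\Pi q+Eq$. Then $Eq$ has no poles, and
$$\bar\partial Eq=-\sum_j(q\,\bar\partial\chi_0)(\zeta+ij\tau)=\sum_{n\ne0}g_n(s)e^{in\alpha y}.$$
The zero mode vanishes because the translates of $\chi_0$ sum to $1$. Hence $Eq=\sum_{n\neq0}e_n(s)e^{in\alpha y}$, where $e_n'-n\alpha e_n=2g_n$.

Let $\|q\|_k$ be the supremum of $|q|$ on the box $A_k=\{|s-k|\le1,\ 1\le\theta\le\pi-1\}$. Three integrations by parts give $|g_n(s)|\lesssim\alpha|n\alpha|^{-3}\|q\|_k$ for $|s-k|\le1/2$. Solving for $e_n$ gives, for these $s$,
$$|Eq|+|\nabla Eq|\lesssim\sum_je^{-\alpha\max(|j|-1,0)}\|q\|_{k+j}.\tag{3.2}$$
By (3.1), the right side is $\lesssim\omega_k$ when $\alpha$ is large. Put
$$p_*=\Pi(\chi q)+Eq,\qquad\hat W\,|dz|^2=\big(\Pi((1-\chi)\omega)+|p_*|\big)|d\zeta|^2 .$$
Then $|\hat Q|\le\hat W$. Property 4 and the first bound in 3 follow directly. We also have $|\nabla p_*|\lesssim\alpha\omega_s$.

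**Step 2: tameness.** A component of $\mathbb C\setminus\Gamma$ lifts to translated strips, which we call sheets. In the coordinate $\zeta$, their density satisfies $\rho\gtrsim\alpha$. Each sheet meeting the support of $\chi_0(1-\chi)$ lies in $\{|\theta|<1\}$, and in $S$ or $S-i\pi$.

On the $j$-th sheet put $t_j=\rho_S/\rho\le1$, where $\rho_S$ is the density of the surrounding strip. By (A5), on that sheet
$$|\nabla\log(\omega/\rho^2)|\le\big(10t_j+4(1-t_j)\big)\rho=\big(10-6(1-t_j)\big)\rho .$$
Differentiating the cutoffs and $|p_*|$ adds $O(\alpha\omega_s/\rho^2)$ to $|\nabla(\hat W/\rho^2)|$. The factor $\rho^{-2}$ multiplying $|p_*|$ has logarithmic gradient at most $4\rho$.

There are $\asymp\alpha$ terms with $\frac14\le|\theta|\le\frac12$, and they have $t_j\lesssim1/\alpha$. They leave a margin $\gtrsim\alpha\omega_s/\rho$. For large $\alpha$, half of this margin absorbs the added terms. Therefore
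$$|\nabla\log(\hat W/\rho^2)|\le\big(10-3\min_j(1-t_j)\big)\rho .$$
Each sheet omits the middle line of its surrounding strip. That line passes within hyperbolic distance $C_\alpha$ of the lift of $z_*$. So (A5) gives $1-t_j\ge\kappa_\alpha\Phi$, which proves 3.

**Step 3: the mass.** Put $R(s)=\int\chi q\,dy=\int_0^\tau p_*\,dy$ and $\Theta=R/|R|$. Let $\Delta_k$ be the contribution of $|s-k|\le3$ to $\Delta$, and set
$$X_k=\int_{|s-k|\le1/2}\Big(\int_0^\tau|p_*|\,dy-|R|\Big)ds .$$
Then $\int\hat W=\int W-\Delta+\sum_kX_k$. It suffices to prove $\sum X_k\lesssim\tau\sum\Delta_k$.

Call $Ae^{it\zeta}$, with $A\in\mathbb C$ and $t\in\mathbb R$, a *model*. Call $k$ *tight* if $\Delta_k\le\eta_0\omega_k$, where $\eta_0$ is a small absolute constant.

For tight $k$, the function $q/\omega_k$ is close to a model of size $\asymp1$ on $\{|s-k|\le4,\ \frac14\le\theta\le\pi-\frac14\}$. Indeed, the normalized data are precompact. A limit with $\Delta_k=0$ has $|q|=\omega$ and $\arg q$ independent of $y$ on an open set, so it is a model.

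We always have $|p_*-R/\tau|\lesssim\omega_k$. If $k$ is not tight, this gives $X_k\lesssim\tau\omega_k\lesssim\tau\Delta_k$. If $k$ is tight, then $\operatorname{Re}(\bar\Theta p_*)\gtrsim\omega_k/\tau$, and so
$$X_k\lesssim\frac{\tau^2}{\omega_k}\int_{|s-k|\le1/2}\sup_y|\operatorname{Im}(\bar\Theta p_*)|^2\,ds.\tag{3.3}$$

Put $\delta_k=\sqrt{\omega_k\Delta_k}$. For tight $k$ the function $a=\arg q$ is harmonic, and the definition of $\Delta_k$ gives
$$\iint_{|s-k|\le3}\chi\,(a-\arg\Theta)^2\lesssim(\delta_k/\omega_k)^2 .\tag{3.4}$$
At a point at distance $u$ from $\{\chi=0\}$, average $\partial_ya$ against a radial bump of radius $\asymp u$ and integrate by parts. Since $\Theta$ does not depend on $y$ and $\chi\asymp u^4$, we obtain
$$\chi|\partial_ya|\lesssim\delta_k/\omega_k\qquad(|s-k|\le2).\tag{3.5}$$

*The term $\Pi(\chi q)$.* Let $g=\operatorname{Im}(\bar\Theta q)$. The function $\Pi(\chi g)$ has zero vertical mean. Hence
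$$\sup_y|\Pi(\chi g)|\le\int|\partial_y(\chi_0\chi g)|\,dy\lesssim\int\big(\chi^{1/2}|g|+\omega_k\chi|\partial_ya|\big)dy .$$
By (3.4) and (3.5), its norm in $L^2(|s-k|\le1/2)$ is $\lesssim\delta_k$.

*The term $Eq$.* We have $\operatorname{Re}(q'/q)=\partial_ya$. By (3.5), on $A_k$ the function $q'/q$ is within $O(\delta_k/\omega_k)$ of a bounded imaginary constant. So there is a model $q_k$, with bounded $t$, such that $\|q-q_k\|_k\lesssim\delta_k$. For non-tight $k$ this holds with $q_k=0$.

The difference of two such models solves a second order linear equation with bounded constant coefficients, and consecutive boxes overlap. Therefore
$$\|q-q_k\|_{k+j}\le C^{|j|+1}\sum_{|i|\le|j|}\delta_{k+i}.\tag{3.6}$$

The formulas of Step 1 define $E$ on models too. We claim that $E(e^{it\zeta})\in e^{its}\mathbb R$. Extend $e^{it\zeta}$ periodically from $\{0<\theta<\pi\}$ to a function $q^0$. Extend
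$$\frac{1-e^{-t\pi}}{1-e^{-t\tau}}\,e^{it\zeta}$$
periodically from $\{0<\theta<\tau\}$ to a function $p^0$, reading the factor as $\pi/\tau$ when $t=0$. These functions have the same jump across $\theta=0$. So $E(e^{it\zeta})$ equals $p^0-\Pi q^0$ minus its vertical mean. Every term is a real multiple of $e^{its}$, which proves the claim.

By the claim and (3.4), $\sup_y|\operatorname{Im}(\bar\Theta Eq_k)|$ has $L^2$ norm $\lesssim\delta_k$. Estimate $E(q-q_k)$ by (3.2) and (3.6). For large $\alpha$, (3.1) and (3.3) then give
$$X_k\lesssim\tau^2\sum_j2^{-|j|}\Delta_{k+j}$$
for tight $k$. Summing over $k$ proves 2. ∎ (Proposition 3.2)

The next lemma is our source of defect.

**Lemma 3.3.** *If $\sum_i(Q_i,W_i)$ is a part of $(Q,W)$ and $|Q_i|\le W_i$, then $\Delta(Q,W)\ge\sum_i\Delta(Q_i,W_i)$. If $W_i\gtrsim a$ and $|\nabla Q_i|\lesssim a/R$ on the disc $|x|<R$, then $\Delta(Q_i,W_i)\gtrsim aR^2$.*

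*Proof.* The first statement is the triangle inequality. For the second, note that $|\int\chi e^{2iy}dy|=(1-\kappa)\int\chi\, dy$ with $\kappa>0$, and $q_i=2Q_i(0)x^2+O(a|x|^3/R)$. So
$$\Big|\int\chi q_i\,dy\Big|\le(1-\kappa)\int\chi\omega_i\,dy+Ca|x|^3/R .$$
Integrate over the range where $|x|/R$ is below a small constant. ∎ (Lemma 3.3)

## 4. Closing the Critical Orbit

From now on $\alpha$ is large and fixed, and constants may depend on it. Fix an integer $N\ge20C_0+4$, with $C_0$ from (A6).

Let $T=(-r,r)$ be a small nice interval, and use the coordinate $Z=(z-c)/r^\alpha$ near $c$. A *$K$-perturbation* is a function $G=\sum\varphi_iG_i$ of $Z$, with at most $K$ terms, of the following form.

- The intervals $I_i\subset[-K,1]$ have length at least $1/K$. Their $2/K$-neighbourhoods are disjoint and lie to the left of $1$.
- The function $G_i$ is holomorphic on the complex $2/K$-neighbourhood of $I_i$ and real on the real line. We put $\|G\|=\max_i\sup|G_i|$.
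- The function $\varphi_i$ is a $C^{N+1}$ spline. It equals $1$ on $I_i$ and $0$ at distance at least $1/K$ from $I_i$. In between it is a rescaled copy of a fixed polynomial.

For small $\|G\|$, let $B$ be the diffeomorphism $Z\mapsto Z+G(Z)$ and put $g=B^{-1}\circ f$. Thus $g=f$ outside $T$. The perturbation is a *$(K,L)$-closing* if the following two conditions hold.

**(C1)** The point $g(0)$ lies in the domain of an entry branch $F:J\to T$ with distortion at most $K$, and
$$\varsigma:=|g(0)-F^{-1}(0)|/r^\alpha\in[1/L,K].$$

**(C2)** The point $0$ is periodic for $g$, and its cycle has at most $L$ points in $T$. Each such point $x\ne0$ satisfies $r/L\le|x|\le(1-1/L)r$. For each such point, including $0$, the value $Z(g(x))$ lies in some $I_i$ at distance at least $1/L$ from its ends. The entry branch at $g(x)$ has derivative of modulus between $r^{1-\alpha}/L$ and $Lr^{1-\alpha}$ there.

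**Proposition 4.1.** *For every $K$ there is $\eta>0$ with the following property. Suppose $f$ has a $(K,L)$-closing with $\|G\|\le\eta\sqrt\varsigma$. Then there is an interval $I\subset\mathcal P$, whose attracting cycles have the period of $0$ under $g$, such that*
$$\operatorname{dist}(c,I)\le C_{K,L}|I|,\qquad\operatorname{dist}(c,I)\le C_K\|G\|/\sqrt\varsigma .$$

Constants in this section may depend on $K$. By Lemma 2.1, choose $z_1\in[r,5r]$ and $z_2\in[10r,50r]$ whose orbits first enter $T$ at $0$. Put $y_i=f(z_i)$ and $a_i=Z(y_i)$.

Let $\Gamma$ be the image of an $\epsilon$-flat embedding fixing $a_1$ and $a_2$, where $\epsilon$ is small in terms of $K$ and $\alpha$. On bounded sets the embedding is within $O(\epsilon)$ of the identity. Call a $C^N$ function $H$ supported in $|Z|\le2K$ *almost holomorphic* if $\bar\partial H$ and its derivatives of order less than $N$ vanish on $\Gamma$.

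**Lemma 4.2.** *Let $B-\mathrm{id}$ be almost holomorphic with small $C^N$ norm $\beta$. Let $(\hat Q,\hat W)$ be a pair on $B\Gamma$ satisfying the gradient bound of Proposition 3.2(3) for $z_*=\pm i$. Put $m=\hat W(i)+\hat W(-i)$. Then there is a pair $(Q,W)$ on $\Gamma$ such that:*

1. *$\langle Q,v\rangle=\langle\hat Q,B_*v\rangle$ whenever $v(a_1)=v(a_2)=0$;*
2. *$\int W\le\int\hat W+C\beta m$;*
3. *for every part $(Q',W')$ of $(\hat Q,\hat W)$, its pullback $(Q'\circ B\,(\partial B)^2,\ W'\circ B\,|\partial B|^2)$ is a part of $(Q,W)$.*

*Moreover, $|\langle\hat Q,H\circ B^{-1}\rangle|\le Cm\|H\|_{C^N}$ for every almost holomorphic $H$.*

*Proof.* On bounded sets, with $D=D(\cdot,\pm i)$, we have $\hat W\lesssim me^{14D}$ by tameness and $d^{N-4}\lesssim e^{-20D}$ by (A6). The last assertion follows from Stokes' formula.

Let $(Q_1,W_1)$ be the pullback of $(\hat Q,\hat W)$. The same bounds give $\int W_1\le\int\hat W+C\beta m$. They also show that, off $\Gamma$, the function $\bar\partial Q_1$ is $O(\beta m)$ and has bounded support. Define
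$$Q(z)=Q_1(z)-\frac1\pi\int\frac{\bar\partial Q_1(w)\,(w-a_1)(w-a_2)}{(z-w)(z-a_1)(z-a_2)}\,dA(w).$$
This function is rational and satisfies 1. The correction is bounded by a multiple $W_2$ of the modulus of a three-point differential, with $\int W_2\lesssim\beta m$. Then $W=W_1+W_2$ satisfies 2 and 3. It remains to show that $W_1$ is tame.

Let $\hat\rho$ be the density for $B\Gamma$, and put $u=\log(\hat\rho\circ B\,|\partial B|/\rho)$. This function is bounded. Write $\mathsf L$ for the hyperbolic Laplacian. The curvature equations, and a direct calculation for $\Phi$, give
$$\mathsf Lu=e^{2u}-1+O(\beta\Phi^{3/2}),\qquad\mathsf L\Phi=2\Phi-8\Phi^{3/2}.$$
Here the error comes from terms containing $\bar\partial B$ or its first two derivatives, so it is $O(\beta d^{N-3})$ with bounded support.

Thus $C\beta\Phi$ is a supersolution and $-C\beta\Phi$ a subsolution. The maximum principle for bounded functions on the hyperbolic plane, followed by the interior gradient estimate, gives $|u|+|\nabla u|/\rho\lesssim\beta\Phi$.

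In particular, $B$ distorts the hyperbolic metric by a factor $1+O(\beta\Phi)$, so it changes the distance to $\pm i$ by a bounded amount. Since $W_1/\rho^2=e^{2u}(\hat W/\hat\rho^2)\circ B$, we get
$$|\nabla\log(W_1/\rho^2)|\le(10-\kappa\Phi+C\beta\Phi)\rho\le10\rho .$$
∎ (Lemma 4.2)

*Proof of Proposition 4.1.* **Step 1: iterated lifts.** Let $\varphi_0$ be a spline equal to $1$ near $Z(g(0))$ and supported within distance $L^{-\alpha}/10$ of it. We work over the bidisc
$$|\lambda|<\lambda_0=2\eta\sqrt\varsigma/\|G\|,\qquad|\nu|<\nu_0,$$
where $\nu_0$ is small in terms of $K,L,\eta$. Note that $\lambda_0\ge2$.

Put $h_0=\mathrm{id}$. Suppose $h_k$ is $\epsilon$-flat and holomorphic in $(\lambda,\nu)$. Let $\Gamma_k=h_k(\mathbb R)$, and let $Z_k$ be the affine coordinate with $Z_k(h_k(y_i))=a_i$. Transplant the splines to $\Gamma_k$ by moving their junction points with $h_k$ and rescaling the polynomials accordingly. In the coordinate $Z_k$, define on $\Gamma_k$
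$$B_k=\mathrm{id}+(1-\lambda)\sum_{i\ge1}\varphi_iG_i+\nu\varphi_0 .$$
Then set
$$c_k=B_kh_k(g(0)),\qquad h_{k+1}(x)=\operatorname{sgn}(x)\,\big(B_kh_k(g(x))-c_k\big)^{1/\alpha}.\tag{4.1}$$
The branches are continued from $(\lambda,\nu)=0$, where $h_k=\mathrm{id}$ and $c_k=c$ for all $k$.

Put $\beta=\eta\sqrt\varsigma$. The curve $\Gamma_k$ has bounded turning. So Whitney's theorem extends $B_k-\mathrm{id}$, with its holomorphic jets, to an almost holomorphic function of norm $O(\beta)$. We take the extension supported close to the supports of the splines. The same applies to its derivatives with respect to the junction points, and along the rays $t\mapsto(t\lambda,t\nu)$.

We show by induction that all $h_n$ are $\epsilon$-flat if $\eta$ is small. Let $v_k$ be the velocity of $h_k$ along a ray, and take a pair $(Q_n,W_n)$ on $\Gamma_n$. Alternate Proposition 3.2 and Lemma 4.2 to obtain pairs $(Q_k,W_k)$ on $\Gamma_k$ for $k=n-1,\dots,0$. Let $\Delta_k$ be the defect of $(Q_k,W_k)$. Let $\mu_k$ be its value $\omega_s$ at the scale $e^{\alpha s}=|h_{k-1}(y_1)-h_{k-1}(y_2)|$.

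The motion of a junction point contributes $O(\beta\mu_k)$ times its normalized velocity. This velocity is the pairing of $v_{k-1}$ with a multiple of a three-point differential of bounded mass. We add these differentials, with their coefficients, to $Q_{k-1}$, and their moduli to $W_{k-1}$. The result is
$$\begin{aligned}\langle Q_k,v_k\rangle&=\langle Q_{k-1},v_{k-1}\rangle+O(\beta\mu_k),\\ \int W_{k-1}&\le\int W_k-\tfrac12\Delta_k+C\beta\mu_k .\end{aligned}\tag{4.2}$$
In Step 2 we prove
$$\sqrt\varsigma\,\sum_{k=1}^n\mu_k\lesssim\sum_{k=1}^n\Delta_k+\int W_0 .\tag{4.3}$$
For small $\eta$, (4.2) and (4.3) give
$$\sqrt\varsigma\,\sum_{k=1}^n\mu_k\lesssim\int W_n .\tag{4.4}$$
Since $v_0=0$, it follows that $\|v_n\|\lesssim\eta$. Lemma 3.1 completes the induction.

**Step 2: proof of (4.3).** Write $F=f^m$ and $y=F^{-1}(0)$. For negative $k$ put $h_k=\mathrm{id}$ and $c_k=c$. Let $\xi>0$ be a small constant and put $\varrho=\xi|F(g(0))|$. Let $H_j\subset f^j(J)$ be the pullbacks of $H_m=(-\varrho,\varrho)$, and put $\xi_j=|H_j|/\operatorname{dist}(H_j,0)$ for $j<m$.

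The intervals $f^j(J)$, $j<m$, are disjoint and lie outside $T$. They have length at most $2r$ by Lemma 2.1. Summing over dyadic scales and using the Koebe principle gives
$$\sum_{j<m}\xi_j^{3/2}\lesssim\xi^{3/2}.\tag{4.5}$$

Fix $k$ and put $l=k-1-m$. Let $\mathbb D_k$ be the disc $|x|<2|h_l(\varrho)|$. Define on it
$$\psi_m=\mathrm{id},\qquad\psi_j=\pm(\psi_{j+1}-c_{k-2-j})^{1/\alpha},$$
with the branch taking $h_l(H_m)$ to $h_{k-1-j}(H_j)$. We claim that each $\psi_j$ is defined and, after rescaling, $C^1$-close to an affine map.

Assume this for all indices larger than $j$. By flatness, for $i\ge j$ the diameter of $\psi_{i+1}(\mathbb D_k)$ is $O(\xi_i^{3/4})$ times its distance to the critical value. So $\psi_j$ is defined. By the chain rule and (4.5), its rescaled Schwarzian derivative is $O(\xi^{3/2})$. Hence it is close to a Möbius map. The points $h_l(-\varrho),0,h_l(\varrho)$ and their images are collinear and equally spaced up to $O(\epsilon+\xi)$. So that Möbius map is nearly affine, which proves the claim.

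For $j<m$ the sets $\psi_j(\mathbb D_k)$ therefore lie in $|\theta|<1/4$. For $j\ge1$ they avoid the support of the perturbation, because $Z\geq1$ on $f^j(J)$.

We have $|H_0|\asymp\xi|y-g(0)|$. With $\xi$ now fixed, the diameter of $B_{k-1}\psi_0(\mathbb D_k)$ is comparable to its distance $e^{\alpha s'}$ from $c_{k-1}$. Flatness gives $\alpha|s-s'|\le2|\log\varsigma|+C$. By (3.1), for large $\alpha$,
$$\omega_{s'}\gtrsim\varsigma^{C/\alpha}\mu_k\gtrsim\sqrt\varsigma\,\mu_k ,$$
where the constant in the exponent is absolute.

Lift $B_{k-1}\psi_0(\mathbb D_k)$ to $\{1/4<\theta<1/2\}$, and restrict the functions $(q,\omega)$ of time $k$ to this lift. By Proposition 3.2(4) and Lemma 4.2(3), this part is carried successively to $\psi_0(\mathbb D_k),\dots,\psi_m(\mathbb D_k)=\mathbb D_k$. Its mass remains $\asymp\omega_{s'}$.

By (3.1) and Cauchy's estimate, on arrival it satisfies the hypothesis of Lemma 3.3. If $l\ge1$, it contributes $\gtrsim\omega_{s'}$ to $\Delta_l$. Otherwise it contributes $\gtrsim\omega_{s'}$ to $\int W_0$.

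These contributions add. Indeed, at each time we first count and discard the parts which have arrived. The others lie in $|\theta|<1/4$, so they are disjoint from the newly created part. Thus the sum of all travelling parts is always a part. This proves (4.3).

**Step 3: convergence.** Put $\Lambda_k(x)=\log(h_k(x)/x)$. Flatness and (4.1) give
$$|\Lambda_k(x)-\Lambda_k(x')|\le\epsilon\big(1+\big|\log|x/x'|\big|\big),\qquad\alpha\Lambda_{k+1}(2)=\Lambda_k(2)+O(\epsilon).\tag{4.6}$$
So $\Lambda_k(2)=O(\epsilon)$, and $h_k(x)$ and $c_k$ are bounded on the bidisc uniformly in $k$.

Let $X$ be the union of the $g$-orbits of $0,y_1,y_2$. It is finite. By (C2), formula (4.1) expresses $h_{k+1}|X$ as $\mathcal T_{\lambda,\nu}(h_k|X)$, where $\mathcal T$ is holomorphic near the identity configuration. We show that this fixed point of $\mathcal T_{0,0}$ is attracting.

At $(\lambda,\nu)=0$, the map $Q_k\mapsto Q_{k-1}$ is the transpose of the linearized lift. So it preserves the finite dimensional space of differentials with poles in $X$. By (4.4), the even parts of the iterates tend to zero on an open set, and hence tend to zero. The map depends only on the even part, so its spectral radius is less than $1$. On affine fields, the eigenvalues of the linearized lift are $0$ and $1/\alpha$. Thus the fixed point is attracting.

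Hence $h_k|X$ and $c_k$ converge for small $(\lambda,\nu)$. By Vitali's theorem they converge on the whole bidisc, to $h$ and $c(\lambda,\nu)$. By (4.1), $h_k$ also converges on the set $Y$ of points whose $f$-orbit first enters $T$ at $0$. The Schwarz lemma gives
$$|c(1,0)-c|\lesssim1/\lambda_0 .\tag{4.7}$$

**Step 4: univalence.** We show that for $\lambda\in[0,1]$ the function $c(\lambda,\cdot)$ is univalent on a disc $|\nu|<\nu_1$, where $\nu_1$ depends only on $K$ and $L$.

Suppose $c(\lambda,\nu)=c(\lambda,\nu')$. Let $e(x)$ be the difference of the two values of $\lim\Lambda_k(x)$, for nonzero $x\in X\cup Y$. For $x\notin T$, if the two maps $h$ agree at $f(x)$, then $e(x)\in i\tau\mathbb Z$.

By (4.6), $|e|<\tau$ for $|x|\ge1/5$. Suppose this holds for $|x|\ge s$, where $r\le s\le1/5$. Backward induction from $0$ shows that $e$ vanishes at the point of $[s,5s]$ given by Lemma 2.1. Then (4.6) gives $|e|\le C\epsilon<\tau$ for $s/2\le|x|\le s$. It follows that $|e|<\tau$ outside $T$, and $e=0$ on $Y$. In particular, the two limit coordinates $Z$ agree.

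For nonzero $x\in X\cap T$, the function $\lim(\Lambda_k(x)-\Lambda_k(z_1))$ is bounded in terms of $L$. So $|e(x)|<\tau$ if $\nu_1$ is small. Backward induction around the cycle now shows that the two maps agree at $g(0)$. The formula for $c_k$ in (4.1) then gives $\nu=\nu'$.

**Step 5: the interval $I$.** Constants may now depend on $L$. Let $\lambda\in[0,1]$ and let $\nu$ be real. Then all $h_k$ are real. Put $c'=c(\lambda,\nu)$ and $R=h(z_1)$.

Consider an entry branch $f^j$ used by the cycle of $g$. Passing to subsequences in (4.1) gives flat homeomorphisms $h',h''$, equal to $h$ on $X\cup Y$, with $f_{c'}^j\circ h'=h''\circ f^j$ on its domain. By (C2), flatness and the Koebe principle,
$$|Df_{c'}^j|\asymp R^{1-\alpha}\tag{4.8}$$
on a neighbourhood of radius $\asymp R^\alpha$ of the corresponding point of $h(X)$.

Differentiate the limit of (4.1) in the direction $(1,\dot\nu)$ which keeps $c'$ fixed. The points of $h(Y)$ are stationary. Going backward around the cycle and using (4.8), the points $h(x)$ with $x\in X\cap T$ have velocity $O(R)$, and the points $h(g(x))$ have velocity $O(R^\alpha)$. The formula for $c'$ then gives $\dot\nu=O(1)$.

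So the real level curves of $c(\lambda,\nu)$ have bounded slope. When $|\lambda-\lambda'|$ is below a fixed constant,
$$c(\lambda,[-\nu_1/4,\nu_1/4])\subset c(\lambda',[-\nu_1/2,\nu_1/2]).$$
By Step 4 and the Koebe theorem, these intervals have comparable lengths. A bounded number of such steps gives
$$|c(1,0)-c|\lesssim|\partial_\nu c(1,0)|.\tag{4.9}$$

Finally take $\lambda=1$, and let $p$ be the period of $0$ under $g$. The point $w=h(g(0))$ satisfies $f_{c'}^{p-1}(w)=0$ and $|w-c'|\lesssim|\nu|R^\alpha$. By (4.8), for small $|\nu|$ and $|x|/R$,
$$|f_{c'}^p(x)|\lesssim R\big(|\nu|+|x/R|^\alpha\big),\qquad|Df_{c'}^p(x)|\lesssim|x/R|^{\alpha-1}.$$
So there is $\nu_2>0$, depending only on $K,L$, such that $f_{c'}^p$ contracts an interval around $0$ into itself whenever $|\nu|<\nu_2$. The resulting cycle has minimal period $p$ at $\nu=0$. It stays attracting, so its period does not change.

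Take $I=c(1,(-\nu_2,\nu_2))$. The two required estimates follow from (4.7), (4.9) and the Koebe theorem. ∎ (Proposition 4.1)

## 5. Rigidity for Bounded Type

A map with bounded scaling has *bounded type* if there is $M$ such that, for all large $n$, every point of $P\cap T_n$ visits $T_{n+1}$ within its next $M$ returns to $T_n$.

**Proposition 5.1.** *If $f_c$ and $f_{c'}$ are topologically conjugate, have bounded scaling, and have bounded type for corresponding levels, then $c=c'$.*

*Proof.* **Geometry.** The *pieces* of generation $n$ are $T_n$ and its entry domains meeting $P$. Each maps onto $T_n$ with bounded distortion.

By Lemma 2.2, $R_{T_n}$ has bounded derivative on the return domains meeting $P$. Comparing the entry branches at $c$ gives $|T_{n+1}|^{1-\alpha}\lesssim|T_n|^{1-\alpha}$. Hence all pieces of generation $n+1$ in $T_n$ have length $\asymp|T_n|$. There are at least two of them. So the length of any piece, relative to its parent, is bounded away from $0$ and $1$.

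This has two consequences. First, replace each piece by the preimage in it of $(1-\delta)T_n$, and keep every $m$-th generation for a large fixed $m$. All children and all complementary gaps are then comparable to their parent, for both maps. By the standard construction for Cantor sets of bounded geometry [MS, Ch. VI], the conjugacy on $P$ extends to a quasisymmetric homeomorphism of $\mathbb R$.

Second, the following holds.

**(G)** *For $x\in P$ and $0<u\lesssim\operatorname{diam}P$, there is an interval $H$ with $|H|\asymp\operatorname{dist}(x,H)\asymp u$ which some iterate maps diffeomorphically onto an interval $\frac12T_n$.*

To see this, take a piece of length $\asymp u$ containing $x$. Pull back into it two pieces of the next generation. Choose one which does not contain $x$, and take its middle part.

**Lifts.** By the Beurling–Ahlfors and Ahlfors–Bers theorems, there is a path $h_0^t$ of real homeomorphisms from the identity to the extended conjugacy, whose velocities extend to the plane with bounded $\bar\partial$-derivative. These velocities have bounded norm. Define
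$$h_{k+1}^t(x)=\operatorname{sgn}(x)\big(h_k^t(f(x))-h_k^t(c)\big)^{1/\alpha}.$$
Every lifted path starts at the identity and ends at a map equal to the conjugacy on $P$. By Proposition 3.2 the norms of the velocities $v_k$ do not increase. By Lemma 3.1 all $h_k^t$ are uniformly quasisymmetric.

So (G) holds uniformly for the moved configurations. The inverse branches are compositions of real roots, and they are univalent on slit planes. The Koebe theorem therefore supplies discs and transported parts as in Step 2 of Section 4.

Let $X\subset P$ be finite and contain $0$, $c$ and $f(c)$. Let $N_k(X)$ be the norm of $v_k$ computed only with differentials whose poles lie in $h_k^t(X)$. We claim that there is $\kappa>0$, independent of $X,k,t$, such that
$$N_k(X)\le(1-\kappa)N_{k-j}(X'),\qquad X'=\bigcup_{i\le j}f^i(X),\tag{5.1}$$
for all $k\ge j$, where $j$ depends only on $X$.

Take a pair $(Q,W)$ with poles in $h_k^t(X)$. Consider the dyadic intervals $I$ meeting $h_k^t(X)$ whose lengths lie between one tenth of its smallest gap and its diameter. Choose $x_I\in I\cap h_k^t(X)$, and put
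$$W_I=W(x_I+i|I|)+W(x_I-i|I|),\qquad\Sigma=\sum_I|I|^2W_I .$$

*An upper bound in terms of $\Sigma$.* Suppose the distances from $z$ to $x_I$ and to $h_k^t(X)$ are both $\asymp|I|$. Near $z$ we have $|Q|\lesssim W_I(|I|/d)^{C}$ by tameness. Since $\log|Q|$ is subharmonic there, $|Q(z)|\lesssim W_I$. Using the maximum principle near the poles and near infinity, we get everywhere
$$|Q(z)|\lesssim\sum_I\frac{W_I|I|^3}{|z-x_I|\,\big|(z-x_I)^2-|I|^2\big|}.$$
The right side is tame and has mass $\lesssim\Sigma$. So Proposition 3.2 gives
$$|\langle Q,v_k\rangle|\le C\,\Sigma\,N_{k-j}(X').\tag{5.2}$$

*A loss of mass in terms of $\Sigma$.* Apply Proposition 3.2 repeatedly to $(Q,W)$, and write $\omega^{(l)}$ for the function $\omega$ at time $l$.

For each $I$, use (G) at $x_I$ and scale $|I|$. Along the resulting branch, pull back the two discs of radius $R/4$ centred at $\pm iR/2$, where $R$ is a small fixed fraction of the length of the image interval. The pullbacks have diameter $\asymp|I|$ and lie at bounded hyperbolic distance from the points $x_I\pm i|I|$. They have bounded overlap, so a fixed multiple of the sum of the restrictions of $(Q,W)$ to them is a part. Transporting it gives
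$$\sum_{(l,s)}\omega_s^{(l)}\gtrsim\Sigma ,$$
where the sum is over the distinct pairs of arrival time $l$ and scale $s=\lfloor\log R\rfloor$.

For each such $(l,s)$, use (G) at the critical value $h_{l-1}^t(c)$ and scale $e^{\alpha s}$. Create a part in $\{1/4<\theta<1/2\}$ as in Step 2 of Section 4. Parts created at the same time have bounded overlap, and they are disjoint from those created before. By Lemma 3.3, the total defect is $\gtrsim\sum\omega_s^{(l)}\gtrsim\Sigma$.

Only finitely many generations are involved, with a bound depending on $X$. So all this happens within $j=j(X)$ steps, and
$$|\langle Q,v_k\rangle|\le\Big(\int W-\kappa_1\Sigma\Big)N_{k-j}(X').\tag{5.3}$$
Together, (5.2) and (5.3) prove (5.1).

Iterating (5.1) gives $N_k(X)\to0$ uniformly in $t$. Testing against three-point differentials shows that the conjugacy is affine on $X$. So it equals $x\mapsto ax$ on $\{0,c,f(c)\}$. Then $c'=ac$ and $|c'|^\alpha=a|c|^\alpha$, which gives $a=1$. ∎ (Proposition 5.1)

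## 6. Proof of the Theorems

**Lemma 6.1.** *Let $F:J\to T=(-r,r)$ be an entry branch with distortion at most $2$ and $\operatorname{dist}(c,J)\le A|J|$. Suppose $\ell=|J|/r^\alpha$ is small in terms of $A$. Then $f$ has a $(10,L)$-closing with $\|G\|/\sqrt\varsigma\le C_A\,\ell^{1/4}$, where $L$ depends only on a lower bound for $\ell$.*

*Proof.* Put $y=F^{-1}(0)$. By the intermediate value theorem there is $w\in J$, $w<y$, with $y-w=|F(w)|^\alpha$. Since $|F(w)|\asymp r(y-w)/|J|$, we have
$$\varsigma=(y-w)/r^\alpha\asymp\ell^{\alpha/(\alpha-1)}.$$
Take $I_1=[-\frac12,\frac12]$, and choose the constant $G_1$ so that $g(0)=w$. Then $\|G\|\le(A+1)\ell$. The successive returns of $0$ to $T$ under $g$ are $F(w)$ and $0$. ∎ (Lemma 6.1)

*Proof of Theorem B.* Suppose that Proposition 4.1 applies to arbitrarily small $T$ with fixed $K$ and $L$. The periods then tend to infinity. Intervals $I$ with different periods are disjoint by (A1), so their lengths tend to zero. This gives the second alternative of the theorem, and in particular $c\in\overline{\mathcal P}$.

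Let $\epsilon_1>0$ be small, depending only on $\alpha$.

**Case I: $0$ is not recurrent.** By (A1), $|Df^n(c)|\to\infty$. Fix a nice $T$ so small that all its entry branches have distortion at most $2$ and the orbit of $c$ stays away from $2T$.

Arbitrarily small neighbourhoods of $c$ map with bounded distortion, avoiding $T$, onto a fixed neighbourhood of a limit point of this orbit. That neighbourhood contains an entry domain. Its pullbacks satisfy Lemma 6.1 with fixed $A$ and $\ell\to0$. The second estimate of Proposition 4.1 gives $c\in\overline{\mathcal P}$.

**Case II: $0$ is recurrent, and $\sigma(U)\le\epsilon_1$ for arbitrarily small nice $U$.** For such $U$, put $T=U'$ and let $J\ni c$ be its entry domain. By (A2) and the Koebe principle, the branch has distortion at most $2$, and
$$\sigma(U')^\alpha\le\ell\lesssim\sigma(U).$$
So Lemma 6.1 and Proposition 4.1 apply.

If $\sigma(U')$ is bounded below along a sequence of such $U$ shrinking to $0$, then $L$ is fixed and we are done. Otherwise, for a small such $U$, the scaling factors of $U,U',U'',\dots$ stay below $\epsilon_1$ and tend to zero. Then $|Df^n(c)|\to\infty$ by (A4). Also $\ell\to0$, so $c\in\overline{\mathcal P}$.

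**Case III: the remaining maps.** These have bounded scaling. To the level $T_n=(-r,r)$ attach the *system* $\Psi^n=(\Psi_1,\dots,\Psi_p)$, where
$$\Psi_i(x)=\big(F_i^{-1}(rx)-c\big)/r^\alpha$$
and $F_i$ is the branch on $J_i$. By Lemma 2.2, these maps are univalent on $|x|<1+\delta$ with $|\Psi_i'(0)|\asymp1$. The systems are precompact for the supremum norm on the unit disc.

Put $A=[-1+2\delta,1-2\delta]$. For a real holomorphic system $\Psi^*$ close to $\Psi^n$, its critical orbit is defined by
$$x_0=0,\qquad|x_j|^\alpha=\Psi^*_{i_j}(x_{j+1}),\qquad x_{j+1}\in A,$$
for as long as this is possible. Its *itinerary* records the indices $i_j$ and the signs of the $x_j$. Call $\Psi^*$ *closed* if this orbit returns to $0$.

A closed system gives a closing of $f$ at level $T_n$, with
$$I_i=\Psi_i[-1+\delta,1-\delta],\qquad G_i=\Psi_i^*\circ\Psi_i^{-1}-\mathrm{id}.$$
Here $K$ depends only on $f$, and $L$ only on $f$ and $\Psi^*$. Condition (C1) holds with $J=J_1$ and $\varsigma\asymp1$. Indeed, $|R_{T_n}(0)|\gtrsim r$, since otherwise $f$ would have an attracting cycle.

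So there is a small $\eta_1>0$ such that we are done if one closed system lies within $2\eta_1$ of infinitely many $\Psi^n$. Suppose this fails. By precompactness, for all large $n$ the $\eta_1$-ball around $\Psi^n$ contains no closed system. We claim that the itinerary is defined and constant on this ball.

If $f$ is infinitely renormalizable, every system in the ball maps $A$ into itself, by Lemma 2.2 and (2.1). A change of sign would produce a closed system. This proves the claim in that case.

Otherwise, Lemma 2.2(3) shows that backward orbits of $0$ stay in $A$. Such an orbit persists throughout the ball, because a quantity under a root could vanish only at a closed system.

Take a deep interval $U$ of the nest $T_n,T_n',\dots$ with a non-central return. The return domain containing $R_U(0)$ contains a point $z$ with $R_U(z)=0$. By (A2), the entry branch $F$ of $U'$ at $c$ extends onto $U$. The points $F^{-1}(\pm z)$ lie on opposite sides of $c$. Their orbits reach $0$ using only $J_1,\dots,J_p$, since they travel in pullbacks of $U$ which contain points of the critical orbit. They share an arbitrarily long initial itinerary with $c$ when $U$ is deep.

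These two points persist throughout the ball. They cannot cross the critical value, because that would give a closed system. So the critical value keeps their common initial itinerary. This proves the claim.

By the claim and precompactness, only finitely many itineraries occur among the $\Psi^n$. The itinerary determines which returns to $T_n$ lie in $T_{n+1}$. For each $n$ the gaps between these returns are bounded, by Lemma 2.2(2). Hence $f$ has bounded type.

Fix a large $n$. For $c'$ close to $c$, the continued branches form a system in the $\eta_1$-ball around $\Psi^n$. So $f_{c'}$ has the kneading sequence of $f_c$, which is not eventually periodic. By (A1), all these maps are conjugate to $f_c$ and have only repelling cycles. None of these parameters lies in $\overline{\mathcal P}$, so none belongs to Case II. They all have bounded scaling, and Proposition 5.1 gives $c'=c$. This is a contradiction. ∎ (Theorem B)

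**Lemma 6.2.** *Only countably many maps $f_c$ have a neutral cycle.*

*Proof.* Let $S_n$ be the set of $(c,x)$ such that $x$ is neutral with minimal period $n$. It is bounded, and its cycles stay away from $0$.

It is also closed. The minimal period could drop only at a point of period $n/2$ with multiplier $-1$. There $f_c^n-\mathrm{id}$ would have a zero of order at least four, whereas negative Schwarzian derivative gives order three.

So $S_n$ is a compact real analytic set. By (A1), it locally has at most one point over each $c$. If it were infinite, its germ at a non-isolated point with largest $c$ would be a single half-branch. But a real analytic curve germ has an even number of half-branches. Hence $S_n$ is finite. ∎ (Lemma 6.2)

*Proof of Theorem A and the Corollary.* Density follows from Theorem B and Lemma 6.2. A parameter satisfying the second alternative of Theorem B is not a Lebesgue density point of the complement of $\mathcal P$. So $|Df_c^n(c)|\to\infty$ for almost every $c\notin\mathcal P$, and these parameters lie in $\mathcal M$ by (A4).

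For parameters in $\mathcal P\cup\mathcal M$, the cycle or the absolutely continuous measure describes almost every orbit [BL], [MS]. Such maps are not infinitely renormalizable and have no wild attractor. ∎ (Theorem A)

## 7. Appendix

For intervals $I\subset T$, where $T\setminus I$ has components $L,R$, put
$$\operatorname{hyp}(I,T)=\log\frac{|L\cup I|\,|I\cup R|}{|L|\,|R|}.$$

**(A1) Negative Schwarzian derivative** [MS]. A diffeomorphic branch $F$ of an iterate does not decrease hyperbolic length. It satisfies the Koebe principle, the minimum principle for $|DF|$, and
$$|DF(a)\,DF(b)|\le\Big(\frac{F(a)-F(b)}{a-b}\Big)^2 .$$
Its inverse is a composition of real roots. So it extends univalently to the plane slit along the real line outside the image of $F$.

The map $f_c$ has at most one non-repelling cycle, and such a cycle attracts $0$. If there is none, then preimages of $0$ are dense in the invariant interval, the kneading sequence determines the conjugacy class, and orbits avoiding a neighbourhood of $0$ expand exponentially.

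**(A2) Extensions** [M], [MN, §2]. If $U$ is nice, every entry branch of $U'$ extends to a diffeomorphism onto $U$. The orbit of $f(\partial U')$ avoids $U$, so no pullback of $U$ contains $f(\partial U')$.

**(A3) Real bounds** [M], [Su], [MS], [SV]. There is $\delta>0$ such that $\sigma(U')\le1-\delta$ for every small nice $U$ with a non-central return. For infinitely renormalizable $f$, the entry branches of each small restrictive interval $T$ extend to diffeomorphisms onto $(1+\delta)T$.

**(A4) Invariant measures.** If the scaling factors of a nest $U,U',U'',\dots$ tend to zero, then $|Df^n(c)|\to\infty$. This follows from Proposition 3.1 and the decomposition in §4 of [MN]: the lower bound there exceeds any given number for all but finitely many decompositions, and the decomposition determines $n$. If $|Df^n(c)|\to\infty$, then $f$ has an absolutely continuous invariant probability measure [BSS1].

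**(A5) Hyperbolic densities.** On a simply connected domain, $1/(2d)\le\rho\le2/d$ and $|\nabla\log\rho|\le2\rho$. If the domain lies in another simply connected domain $S$, and $t=\rho_S/\rho$, then
$$|\nabla\log t|\le2(1-t)\rho .$$
This is Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ for univalent self-maps of the disc fixing $0$. If the smaller domain omits $w\in S$, comparison with the punctured disc gives $1-t\gtrsim e^{-2D_S(\cdot,w)}$.

**(A6) Flat curves.** An $\epsilon_0$-flat embedding is uniformly quasisymmetric. Its image has bounded turning and bounds two uniform quasidiscs. In the normalization of Section 4, on bounded sets,
$$D(z,\pm i)\le C+C_0\log^+(1/d(z)),$$
with an absolute constant $C_0$ [GO].

*Constants.* The notation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means that both $a\lesssim b$ and $b\lesssim a$ hold. The permitted dependence is stated in Sections 3 and 4. In Lemma 2.2, Section 5, and Cases I and III of Section 6, constants may depend on the maps but not on the level.
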